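\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\bS}{\mathbf S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\hb}{\hat b}
\newcommand{\hn}{\hat n}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Lowest levels of the Heisenberg ferromagnet on a ring\\ at given spin or momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spin-$1/2$ Heisenberg ferromagnet on a ring of $N$ sites. For all sufficiently large $N$ and every $k\le N/2$ we prove Sutherland's conjecture: the lowest states of momentum $\pm2\pi k/N$ are exactly the lowest states of total spin $N/2-k$. Their energy obeys the formula of Dhar and Shastry with relative error $O(1/N)$. We also prove that ferromagnetic ordering of energy levels fails on every sufficiently long even ring, and fails exactly once: the lowest singlet lies below the lowest triplet by $(2\pi^2+o(1))/N^3$. The proofs combine a comparison with the Haldane--Shastry chain and an intertwining relation which replaces the Yangian symmetry on the ring.
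\end{abstract}

\section{Introduction}

In the Heisenberg ferromagnet each site of a lattice carries a quantum spin $1/2$, and two neighbouring spins pay one unit of energy for forming a singlet. On a ring of $N$ sites the total spin and the momentum are conserved. The ground states have the maximal spin $N/2$ and momentum zero. The first excited states are single spin waves, with spin $N/2-1$, momentum $\pm2\pi/N$ and energy $1-\cos(2\pi/N)$.

A basic question is which state is lowest when the spin or the momentum is prescribed. Sutherland \cite{Su} found low-lying solutions of the Bethe equations in which a macroscopic number $k$ of spin waves form one bound state, of spin $N/2-k$ and momentum $2\pi k/N$. By Sutherland's conjecture we mean the assertion that the lowest state of this spin has this momentum, up to sign, and conversely. Dhar and Shastry \cite{DS} observed this relation between spin and momentum numerically for $N\le16$. They interpreted the states as Bloch walls, in which the magnetization winds once around a cone, and argued that their energy is $2\pi^2d(1-d)/N$ with $d=k/N$. Finite-size corrections and the stability of such solutions were studied non-rigorously in \cite{BTZ,BBG}. Computing a particular Bethe state does not, however, show that no other state lies below it.

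The question is tied to ferromagnetic ordering of energy levels, the property that the lowest energy decreases as the total spin increases. Nachtergaele, Spitzer and Starr \cite{NSS} proved it for open chains, and on every graph the first excited level contains a single spin wave \cite{CLR}. Spitzer, Starr and Tran \cite{SST} found that the ordering fails on small even rings. Heson, Starr and Thornton \cite{HST} extended the numerical evidence to $N=20$, proved that the lowest singlet is non-degenerate, and argued heuristically that it lies below the lowest triplet on long even rings.

Here we settle both problems for large $N$. The states concerned have energy of order $N^{-1}$, while the level spacings to be resolved are as small as $N^{-3}$. Rigorous spin-wave theory \cite{CGS,NS} concerns low-temperature free energies and does not give information of this precision. We proceed in two stages. First we compare the chain with the Haldane--Shastry chain \cite{Ha,Sh}, whose spectrum is known, by a Bogoliubov approximation (cf.\ \cite{Se}) around a helix. This resolves spacings of order $N^{-2}$.

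The second stage is algebraic. The Yangian generator of the Heisenberg chain commutes with the Hamiltonian only up to boundary terms \cite{Be}. Pasquier and Saleur \cite{PS} showed, for the quantum algebra of the anisotropic chain, that a symmetry broken in this way can survive on the ring as an intertwining relation. We use a relation of this kind to lower the total spin at fixed momentum, with a known change of energy.

\section{Definitions and notation}

Limits are taken as $N\to\infty$. Statements about large $N$ are proved along arbitrary sequences of the parameters, and we pass to subsequences without comment. Positive constants $c,C$ do not depend on $N$. We write $\ev X$ for the expectation in the unit vector under discussion. For an operator $D\ge0$ we put $\|\phi\|_D^2=\ev{\phi,D\phi}$, and $X=O(D)$ means $|\ev{\phi,X\phi}|\le C\|\phi\|_D^2$ for all $\phi$. By polarization this implies $|\ev{\phi,X\phi'}|\le 2C\|\phi\|_D\|\phi'\|_D$.

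\subsection{State space and Hamiltonian}

Each site $x\in\mathbb Z_N$ carries a spin $\bS_x$ acting on $\mathbb C^2$, and $\bS=\sum_x\bS_x$. Let $P_{xy}$ exchange two sites, so that $h_{xy}=\frac12(1-P_{xy})=\frac14-\bS_x\cdot\bS_y$ projects on their singlet. For $r\in\mathbb Z_N$ let $|r|$ be the distance to $0$. We set
\[
\gamma=2\pi/N,\qquad \eps_r=1-\cos\gamma r,\qquad \eps=\eps_1,\qquad H_r=\sum_xh_{x,x+r}.
\]
The Hamiltonian is $H_1$, and $E_N(S)$ is its lowest eigenvalue at total spin $S$. We mostly work with $H=H_1/\eps$.

A vector has \emph{index} $m$, or momentum $\gamma m$, if it transforms under translations like $\sum_xe^{i\gamma mx}S_x^-|\!\uparrow\cdots\uparrow\rangle$. The \emph{sector} $(k,m)$ consists of the vectors of spin $N/2-k$ and index $m$. Let $e(k,m)$ be the lowest eigenvalue of $H$ in this sector, or $+\infty$ if it is trivial, and put $e(m)=\min_ke(k,m)$. By reflection symmetry it suffices to consider $0\le k,m\le N/2$.

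We record three elementary facts. An operator $X$ which is odd under $P_{xy}$ satisfies
\begin{equation}\label{odd}
X=h_{xy}X+Xh_{xy}.
\end{equation}
On three sites the three projectors $h$ vanish on spin $3/2$. On the multiplicity space of spin $1/2$ they project on three unit vectors with sum zero. Hence $\|h_{xz}\phi\|\le\|h_{xy}\phi\|+\|h_{yz}\phi\|$, and we obtain the moving particle inequality
\begin{equation}\label{move}
h_{x,x+r}\le r\sum_{s=0}^{r-1}h_{x+s,x+s+1}\quad(0<r<N),\qquad H_r\le|r|^2H_1 .
\end{equation}
Finally,
\begin{equation}\label{area}
\bS_x\times\bS_y+\bS_y\times\bS_z+\bS_z\times\bS_x=O(h_{xy}+h_{yz}).
\end{equation}
Indeed, the left side is Hermitian and totally antisymmetric. It annihilates the symmetric states, since three spins have no antisymmetric state.

\subsection{Comparison Hamiltonians and Yangian generators}

The Haldane--Shastry Hamiltonian and the mean-field Hamiltonian are
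\[
A=\frac1{N-1}\sum_{r\ne0}\frac{H_r}{\eps_r},\qquad
B=\frac1N\sum_{r\ne0}H_r=\frac{N+2}4-\frac{\bS^2}N .
\]
We put
\[
A_k=\frac{k(N-k)}{N-1},\qquad B_k=\frac{k(N-k+1)}N=A_k+\frac{k(k-1)}{N(N-1)} .
\]
Both increase with $k\le N/2$, and $B=B_k$ at spin $N/2-k$. We also need the vector operators
\[
J_l=\sum_xe^{i\gamma lx}\,\bS_x\times\bS_{x+1},\qquad
Y=\sum_{r=1}^{N-1}\Big(1-\frac{2r}N\Big)\sum_x\bS_x\times\bS_{x+r},\qquad
\Lambda=\sum_{r=1}^{N-1}\cot\frac{\pi r}N\sum_x\bS_x\times\bS_{x+r}.
\]

\subsection{Fourier modes}

Let $\sigma_j=\frac2N\sum_xe^{i\gamma jx}\bS_x$. Its components have norm at most $1$, and their commutators have norm $O(1/N)$. A \emph{polynomial} is a polynomial in finitely many of these components, with bounded coefficients and degree. For fixed $j,l$ we call
\[
\sigma_j^a\sigma_l^b,\qquad \frac1N\sum_xe^{i\gamma lx}S_x^aS_{x+1}^b,\qquad J_l^a,\qquad Y^a/N^2,\qquad\Lambda^a/N^2
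\]
the \emph{basic observables}. Up to a term of norm $O(1/N)$, each of them has an expansion $Z=\sum_{j,a,b}c_j^{ab}\sigma_j^a\sigma_{l-j}^b$ in symmetrized products. Here $|c_j^{ab}|\le C(1+|j|)$, and each $c_j^{ab}$ converges at rate $O(1/N)$. Let $Z^\flat$ be the sum of the terms containing one of $\sigma_0,\sigma_{\pm1}$, with the limiting coefficients, and let $Z^\sharp=Z-Z^\flat$. For example,
\begin{equation}\label{flat}
J_0^\flat/\pi=2\pi(Y/N^2)^\flat=2(\Lambda/N^2)^\flat=i\,\sigma_1\times\sigma_{-1}.
\end{equation}

\subsection{Spin waves and helices}

Choose a right-handed orthonormal frame at each site, and let $\bS'_x$ be the vector of spin components in that frame. Put $b_x=S_x'^1+iS_x'^2$, $n_x=b_x^\dagger b_x$ and $h'_{xy}=\frac14-\bS_x'\cdot\bS_y'$, and
\[
\hb_l=N^{-1/2}\sum_xe^{-i\gamma lx}b_x,\qquad\hn_l=\hb_l^\dagger\hb_l .
\]
Then $\hb_l\hb_l^\dagger\le\hn_l+1$. The following operators conserve the number $\cN=\sum_xn_x$ of flipped spins:
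\[
\cK=\frac1\eps\sum_xh'_{x,x+1},\qquad \cP=\frac1\gamma\Im\sum_xb_x^\dagger b_{x+1},\qquad
\cT=\cK+\cN+1,\qquad\cR=\frac{(\cN+1)\cT}N .
\]
The \emph{local index} of a vector is its index with respect to the translation $b_x\mapsto b_{x+1}$.

A \emph{circle} is a configuration $g_x=\mu\mathbf e_3+\nu(\mathbf e_1\cos\gamma x+\mathbf e_2\sin\gamma x)$, where $\mu^2+\nu^2=1$ and $(\mathbf e_1,\mathbf e_2,\mathbf e_3)$ is any right-handed orthonormal basis. Its frames have $g_x$ as third axis and the tangent as second axis. With $\mu_\pm=(1\pm\mu)/2$, the spin components in the basis $\mathbf e_a$ are
\begin{equation}\label{frame}
S_x^3=\mu(\tfrac12-n_x)-\tfrac\nu2(b_x+b_x^\dagger),\qquad
S_x^+=e^{i\gamma x}\big(\nu(\tfrac12-n_x)+\mu_+b_x-\mu_-b_x^\dagger\big).
\end{equation}
The frames at $x$ and $x+r$ differ by a rotation about $\mathbf e_3$. Therefore
\begin{equation}\label{Hr}
H_r=\cos\gamma r\sum_xh'_{x,x+r}+\sin\gamma r\Big(\mu\Im\sum_xb_x^\dagger b_{x+r}+\nu C_r\Big)+\eps_r\Big(\frac N4-U_r\Big),
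\end{equation}
where $U_r=\sum_xS_x^3S_{x+r}^3$ and $C_r=\pm\Im\sum_x(n_xb_{x+r}-b_xn_{x+r})$, the sign being immaterial. A vector with $S^3=N/2-k$ and index $m$ has local index $m-k$.

The Bloch wall of \cite{DS} is the unit vector $\chi_m\propto(\sum_xe^{i\gamma x}S_x^-)^m|\!\uparrow\cdots\uparrow\rangle$. It has index $m$ and $\ev{H_r}=\eps_rA_m$, so that
\begin{equation}\label{upper}
\ev{\chi_m,H\chi_m}=\ev{\chi_m,B\chi_m}=A_m,\qquad e(m)\le A_m .
\end{equation}

\section{Results}

We begin with the known spectrum of $A$ and with the two propositions on which the proofs rest. A \emph{motif} is a sequence of integers $0<m_1<\dots<m_p<N$ with $m_{i+1}-m_i\ge2$.

\begin{theorem}[\cite{HHTBP,BGHP}; see also \cite{Ug,LPS}]\label{HS}
The operator $\Lambda$ commutes with $A$. The state space is a direct sum of subspaces labelled by motifs. On the subspace of a motif, $(N-1)A=\sum_im_i(N-m_i)$ and the index is $\sum_im_i$. As a representation of $SU(2)$ this subspace is the tensor product of the spins
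\[
\tfrac12(m_1-1),\qquad\tfrac12(m_{i+1}-m_i-2)\quad(1\le i<p),\qquad\tfrac12(N-m_p-1).
\]
The empty motif carries spin $N/2$.
\end{theorem}

\begin{proposition}\label{intertwine}
For $N\ge3$ one has the intertwining relation $[H_1,Y]=\frac2N[\bS^2,J_0]$.
\end{proposition}

\begin{proposition}\label{compare}
{\rm(i)} On the whole state space $H\ge2A-B-o(N)$.

Suppose now that $k/N\to\beta\in(0,\frac12]$.

{\rm(ii)} On the vectors of spin $N/2-k$,
\[
H\ge2A-B-\beta^2-\tfrac23\pi^2\beta^2(1-\beta)^2-o(1).
\]

{\rm(iii)} For a suitable constant $C_0$, the operator $\cD=H-B+(B-B_k)^2/N+C_0$ satisfies $\cD\ge1$ on the whole state space, and $Z^\sharp=O(\cD/N)$ for every basic observable $Z$.

{\rm(iv)} In unit vectors with $\ev\cD\le C$, the joint moments of the $\sigma_j$ converge along a subsequence to those of the Fourier coefficients of a random circle with $\nu^2=4\beta(1-\beta)$.
\end{proposition}

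\begin{remark}
By \eqref{flat} and (iii), the operators $J_0$, $Y$ and $\Lambda$ are nearly proportional on low-lying states. Proposition~\ref{intertwine} then says that $Y$ nearly commutes with $H-2\bS^2/N$ on these states. Both propositions are proved in the appendix.
\end{remark}

Our main results are the following two theorems.

\begin{theorem}\label{main}
There is $N_0$ such that for all $N\ge N_0$ and all $0\le k,m\le N/2$ with $m\ne k$,
\[
e(k,k)<e(k,m),\qquad e(k,k)<e(m,k).
\]
Thus the lowest states of spin $N/2-k$ are exactly the lowest states of momentum $\pm2\pi k/N$. Their energy satisfies
\begin{equation}\label{energy}
\frac{k(N-k)}{N-1}-\frac{2k}N\ \le\ \frac{E_N(N/2-k)}{1-\cos(2\pi/N)}\ \le\ \frac{k(N-k)}{N-1}.
\end{equation}
\end{theorem}

\begin{remark}
The lower bound in \eqref{energy} proves the formula of \cite{DS}, uniformly in $k$. Since $2H_1$ is minus the generator of the symmetric exclusion process, the theorem also identifies the slowest mode of that process at each wave number, at half filling.
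\end{remark}

\begin{theorem}\label{foel}
For all sufficiently large $N$ one has $E_N(S)>E_N(S+1)$ whenever $1\le S\le N/2-1$. For even $N$, on the other hand,
\[
E_N(1)-E_N(0)=\frac{2\pi^2}{N^3}\,(1+o(1)).
\]
\end{theorem}

\begin{remark}
The proofs give no explicit value of $N_0$, so short rings are not covered. For odd $N$ we do not decide the order of the two levels $S=\frac12$ and $S=\frac32$.
\end{remark}

\section{Proofs}

\subsection{Spin-wave estimates}

The first lemma holds for any choice of frames.

\begin{lemma}\label{sw}
Let $r\ne0$ and $|f_x|\le1$, let $j$ and $L$ be fixed, and let $N$ be large.

{\rm(a)} $\sum_xn_xn_{x+r}=O(\cR)$ and $\sum_xn_xb_{x+r}=O(\sqrt{\cR\cT})$. Moreover
\[
\sum_xf_x(n_xb_{x+r}-b_xn_{x+r})=O(\gamma|r|\sqrt{\cR\cT}),\qquad\sum_xf_x\Im b_x^\dagger b_{x+r}=O(\gamma|r|\cT).
\]

{\rm(b)} $\sum_xe^{i\gamma jx}b_xb_{x+r}=O(\cT)$, and
\[
\sum_xb_xb_{x+r}=\sum_{|l|\le L}(1-|l|/L)\cos(\gamma lr)\,\hb_l\hb_{-l}+O(L^{-1/2}\cT).
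\]

{\rm(c)} There is $\cK_L\ge0$ commuting with $\cN$ such that, up to errors $O_L(\cR)$,
\[
\cK=\sum_{|l|\le L}l^2\hn_l+\cK_L,\qquad\cP=\sum_{|l|\le L}l\,\hn_l+O(\cK_L/L),\qquad\cN=\sum_{|l|\le L}\hn_l+O(\cK_L/L^2).
\]

{\rm(d)} On the vectors of local index $G$ one has $(1-1/N)\cP=(1-\cN/N)\gamma^{-1}\sin\gamma G+O(\cR)$.

Only the constants in $O_L$ depend on $L$.
\end{lemma}

\begin{proof}
(a) Let $0<r,r'<N$ and $h'=h'_{x+r,x+r'}$. The path from $x+r$ to $x+r'$ can be taken to avoid $x$, so \eqref{move} gives
\begin{equation}\label{mixed}
\sum_xn_xh'\le|r-r'|\,\eps\,\cN\cK .
\end{equation}
Since $1-2h'$ conjugates $n_{x+r}$ into $n_{x+r'}$, we have $n_xn_{x+r}\le2n_xn_{x+r'}+8n_xh'$. Averaging over $r'$ gives the first bound. The others follow from it, \eqref{move} and the Cauchy--Schwarz inequality, applied between eigenspaces of $\cN$. Indeed, $n_xb_y=n_xb_y\,n_xn_y$, the range of $n_xb_y-b_xn_y$ lies in that of $h'_{xy}$, and $\Im b_x^\dagger b_y$ is odd and vanishes on an empty pair of sites.

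(b) Let $\phi_n$ be the component of $\phi$ with $\cN=n$. By \eqref{odd},
\[
|\ev{\phi_{n-2},b_x(b_{x+r}-b_{x+r'})\phi_n}|\le C\|\phi_{n-2}\|\,\|n_xh'\phi_n\|+C\|h'\phi_{n-2}\|\,\|n_x\phi_n\| .
\]
By \eqref{mixed} and \eqref{move}, replacing $r$ by $r'$ therefore changes either sum by $O(\sqrt{|r-r'|/N}\,\cT)$. The uniform average over $r'$ gives the first claim. For the second claim note that the sum is even in $r$, and average with the Fej\'er kernel of order $L$ centred at $r$. The value $r'=0$ has weight at most $L/N$.

(c) Put $d_x=(1-n_x)(1-n_{x+1})(b_{x+1}-b_x)$ and $p_x=b_xb_{x+1}$, and define $\hat d_l$ like $\hb_l$. Then $b_{x+1}-b_x=d_x-d_x^\dagger p_x$ and
\begin{equation}\label{parseval}
\cK=\frac1{2\eps}\sum_l\hat d_l^\dagger\hat d_l,\qquad\cP=\frac1\gamma\Im\sum_l\hb_l^\dagger\hat d_l .
\end{equation}
Let $\omega_l=e^{i\gamma l}-1$. For a unit vector $\phi$ with $\cN=n$ put
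\[
\rho_l=\ev{\hb_l\phi,(\omega_l\hb_l-\hat d_l)\phi}/\omega_l,
\]
where $\omega_0$ is to be read as $\gamma$ in denominators. For bounded coefficients $c_l$ let $\kappa(s)=N^{-1}\sum_lc_le^{i\gamma ls}/\omega_l$. Since $d_xb_x=p_x=-d_xb_{x+1}$,
\begin{equation}\label{rho}
\sum_lc_l\rho_l=(\kappa(1)-\kappa(0))\sum_x\|p_x\phi\|^2-\sum_{x,y}\kappa(y-x)\ev{b_yd_x\phi,p_x\phi}.
\end{equation}
Here $\kappa(1)-\kappa(0)=N^{-1}\sum_{l\ne0}c_l$ and $\|\kappa\|_2^2\le CN$. An operator $\sum_yf_yb_y$ has norm at most $\sqrt n\|f\|_2$ on $\{\cN\le n\}$. Hence (a) yields $\sum_l|\rho_l|\le C\ev\cR$. Define $\cK_L$ by
\[
2\eps\ev{\cK_L}=\sum_{|l|\le L}\|(\hat d_l-\omega_l\hb_l)\phi\|^2+\sum_{|l|>L}\|\hat d_l\phi\|^2 .
\]
Expanding the squares gives the formula for $\cK$. The formula for $\cN$ follows by applying Cauchy--Schwarz to $\ev{\hn_l}=\ev{\hb_l\phi,\hat d_l\phi}/\omega_l+\rho_l$ for $|l|>L$. The formula for $\cP$ then follows from \eqref{parseval}.

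(d) Let again $\cN\phi=n\phi$. Put $T_x=(1-2h'_{x,x+1})\cdots(1-2h'_{1,2})$, $T_0=1$ and $\Phi_x=T_{x-1}^{-1}(1-n_x)\phi$. As $T_{N-1}$ is a translation, $\Phi_N=e^{-i\gamma G}\Phi_1$. Also $\|\Phi_1\|^2=1-n/N$. The increment
\[
\xi_x=\Phi_{x+1}-\Phi_x=2T_x^{-1}(1-n_{x+1})h'_{x,x+1}\phi
\]
is supported on configurations with $n_{x+1}=1$. So at most $n$ increments are non-zero at any one configuration, and
\[
(e^{-i\gamma G}-1)\|\Phi_1\|^2=\sum_{x=1}^{N-1}\ev{\Phi_1,\xi_x}=\sum_{x=1}^{N-1}\ev{\Phi_{x+1},\xi_x}+O(n\eps\ev\cK).
\]
Taking imaginary parts proves the claim, because $\Im\ev{\Phi_{x+1},\xi_x}=-\gamma\ev\cP/N$.
\end{proof}

We shall apply these estimates to weighted eigenvectors. If $X\psi=E\psi$ with $X$ Hermitian, $W=e^{-\tau\cN/2}$ and $\phi=W\psi/\|W\psi\|$, then
\begin{equation}\label{weight}
E=\Re\ev{\phi,WXW^{-1}\phi}.
\end{equation}
On the right, the part of $X$ which changes $\cN$ by $\pm q$ is multiplied by $\cosh(q\tau/2)$. A bound $X=O(D)$ with $[D,\cN]=0$ passes to each such part, as one sees by conjugating with $e^{it\cN}$.

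\subsection{Proof of Theorem \ref{main}}

We distinguish two cases according to the size of $\max(k,m)/N$.

\subsubsection{Low density}

\begin{lemma}\label{dilute}
Let $\max(k,m)=o(N)$. Then $e(k,m)>A_{\max(k,m)}$ for large $N$ if $k\ne m$, and $e(k,k)\ge A_k-o(k/N)$.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Let $\psi$ be a normalized highest weight eigenvector in the sector $(k,m)$, with eigenvalue $E\le A_{\max(k,m)}$. We must show that $m=k$ and $E\ge A_k-o(k/N)$. In Steps 1 and 2 all frames are the standard one. Thus $\cK=H$, $\cN\psi=k\psi$ and $\hb_0\psi=0$.

\emph{Step 1: $m>k$.} Here $\ev\cK\le m$ and $\ev\cR=o(m)$, and Lemma~\ref{sw}(d) gives $\ev\cP=m+o(m)$. Apply Lemma~\ref{sw}(c) to $\cK-\cP$ with a large fixed $L$. This shows that $\ev{\cK_L}$ and the $\ev{\hn_l}$ with $l\ne1$, $|l|\le L$ are $o(m)$. Hence $m-o(m)\le\ev{\hn_1}\le k$. It follows that $k\to\infty$ and $\ev{\hn_1}/k\to1$.

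\emph{Step 2: $m\le k$.} Put $F=\|\hb_1^2\psi\|^2+\|\hb_{-1}^2\psi\|^2$ and $M=\|\hb_1\hb_{-1}\psi\|^2$. We claim that
\begin{equation}\label{hartree}
E\ge k-\frac{k(k-1)}N+\frac{6M}N-o(k^2/N).
\end{equation}
Since $E\le k$, Lemma~\ref{sw}(c) applied to $\cK-\cN$ shows that $\sum_{l\ne\pm1}\ev{\hn_l}$ and $\ev{\cK_L}$ are $O(k^2/N)$ for large fixed $L$. In particular $F+2M=k(k-1)+o(k^2)$. Let $f_x^\pm=N^{-1/2}(e^{i\gamma x}\hb_1\pm e^{-i\gamma x}\hb_{-1})$. In the norm $(\sum_x\|\cdot\|^2)^{1/2}$ we have
\begin{equation}\label{fields}
b_x\psi=f_x^+\psi+O(k/\sqrt N),\qquad d_x\psi=i\gamma f_x^-\psi+o(\gamma\sqrt k),\qquad p_x\psi=(f_x^+)^2\psi+o(k/\sqrt N).
\end{equation}
The first two relations restate the preceding bounds. For the third, choose $k\ll\ell\ll N$ and replace $b_{x+1}$ in $p_x$ by the average of $b_{x+r}$ over $2\le r\le\ell$. We have
\[
\|b_x(b_{x+1}-b_{x+r})\psi\|^2=2\ev{n_xh'_{x+1,x+r}}+2\ev{n_xn_{x+1}n_{x+r}},
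\]
so the squared error is at most $C(\ell/N+k/\ell)k^2/N$ by \eqref{mixed} and Lemma~\ref{sw}(a). The average has norm $O(\sqrt{k/\ell})$, and $f_x^\pm$ has norm $O(\sqrt{k/N})$. The first relation therefore allows us to replace $b_x$, and then the average, by $f_x^+$.

Split the sum for $\cK$ in \eqref{parseval} at $|l|=L$. For $0<|l|\le L$ we use
\[
\|\hat d_l\psi\|^2/2\eps\ge\|\hat d_l\psi/\omega_l\|^2\ge\ev{\hn_l}-2\Re\rho_l .
\]
Moreover $\sum_{|l|>L}(\ev{\hn_l}-\rho_l)=\sum_{|l|>L}\ev{\hb_l\psi,\hat d_l\psi}/\omega_l=O(k^2/(NL))$, with a constant independent of $L$. Up to this error, the modes $|l|\le L$ thus contribute at least $k-\Re\sum_{l\ne0}c_l\rho_l$, where $c_l=2$ for $|l|\le L$ and $c_l=1$ otherwise. For these coefficients \eqref{fields} gives
\[
\sum_y\overline{\kappa(y-x)}\,b_yd_x\psi=-2(f_x^-)^2\psi+o(k/\sqrt N),
\]
and \eqref{rho} becomes
\[
\sum_{l\ne0}c_l\rho_l=\frac{(F+4M)+2(F-4M)}N+o(k^2/N).
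\]

The vector $d_x\psi$ vanishes on configurations in which $x$ or $x+1$ is occupied. There its parts with $|l|>L$ and with $|l|\le L$ are opposite. By \eqref{fields}, the modes $|l|>L$ therefore contribute at least
\[
\sum_x\ev{f_x^-\psi,(n_x+n_{x+1}-n_xn_{x+1})f_x^-\psi}-o(k^2/N)=\frac{2F}N-o(k^2/N).
\]
Adding the two contributions and letting $L\to\infty$ proves \eqref{hartree}.

Since $E\le A_k$, we conclude that $M=o(k^2)$. Regard $\psi$ as a bosonic wave function which vanishes at coinciding points. The $\hb_l$ act on it as ordinary annihilation operators. With probability tending to one, all but $o(k)$ particles are thus in the mode $1$, or all but $o(k)$ are in the mode $-1$. For bounded $k$ this forces $m=k$, and \eqref{hartree} completes the proof. For $k\to\infty$ we may assume that the first alternative has probability at least $1/3$. If necessary we reflect $\psi$, which changes its index to $-m$.

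\emph{Step 3: expansion around the helix.} In the remaining cases $k\to\infty$. The operator $\hb_1/\sqrt k$ converges in moments to a bounded random variable $w$ with uniform phase, and $|w|=1$ with positive probability. Take the circle with standard axes and $\mu=1-2k/N$, so that $\nu^2\sim4k/N$. In the notation used so far, its number of flipped spins is $k+\mu\cN-\frac12\nu\sqrt N(\hb_1+\hb_1^\dagger)$. Divided by $k$, this converges in law to $2-2\Re w$, which has $0$ in its support.

From now on all operators refer to the frames of this circle, and expectations refer to the vector $\phi$ of \eqref{weight} with $\tau=1$. We have just seen that $\|W\psi\|^2\ge e^{-s/2}$ for some $s=o(k)$, and we may assume $s\to\infty$. So $\cN=n$ has probability at most $e^{-n/2}$ for $n\ge s$, and $\ev{(\cN+1)^2}=o(k)\ev\cT$. The range $\cN>\sqrt{kN}$ is negligible. In the complementary range Lemma~\ref{sw}(c) gives $\cT\le2\cK_L+C_L(\cN+1)$. Hence
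\begin{equation}\label{Rsmall}
\ev\cR=o\big(\ev{\cK_L}+\nu^2\ev\cT\big).
\end{equation}
By \eqref{frame}, the equations $S^3\psi=\frac12\mu N\psi$ and $S^+\psi=0$ become
\begin{gather*}
(e^{1/2}\hb_0+e^{-1/2}\hb_0^\dagger)\phi=-\frac{2\mu}{\nu\sqrt N}\,\cN\phi,\\
\mu_+e^{1/2}\hb_{-1}\phi=\mu_-e^{-1/2}\hb_1^\dagger\phi+\frac\nu{\sqrt N}\sum_xe^{i\gamma x}n_x\phi .
\end{gather*}
The first gives $\ev{\hn_0}\le C+o(\ev\cT)$, whence $\ev\cT\le C(\ev\cK+1)$ by Lemma~\ref{sw}(c). The second gives $\ev{\hn_{-1}}=o(\nu^2)\ev\cT$.

Let $\bar U$ be the average of $U_r$ over $r\ne0$. Then $(N/4-\bar U)\psi=A_k\psi$. By \eqref{Hr}, $\psi$ is an eigenvector of
\[
\cos\gamma\,\cK+\frac{\sin\gamma}\eps(\mu\gamma\cP+\nu C_1)-(U_1-\bar U)
\]
with eigenvalue $E-A_k$. All constant and one-site terms cancel in $U_1-\bar U$. Using \eqref{weight}, \eqref{Rsmall} and Lemma~\ref{sw}, we get for large $N$
\begin{align*}
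E-A_k\ge{}&\sum_{0<|l|\le L}\Big(l^2+2\mu l-\frac{\nu^2}2\Big)\ev{\hn_l}+\Big(1-\frac CL\Big)\ev{\cK_L}\\
&-C\nu^2\sum_{l=1}^L\sqrt{\ev{\hn_l}\ev\cT}-\frac{C\nu^2}{\sqrt L}\ev\cT .
\end{align*}
The coefficient of $\ev{\hn_l}$ is at least $l^2+1$ for $l>0$, at least $\frac32\nu^2$ for $l=-2$, and at least $l^2/4$ for $l\le-3$. The term $l=-1$ is negligible. The terms with $l>0$ absorb the square roots at a cost $C_L\nu^4\ev\cT$. Thus
\[
E-A_k\ge c\nu^2\ev\cK-CL^{-1/2}\nu^2(\ev\cK+1),
\]
with $c,C$ independent of $L$. As $L$ is arbitrary, $E\ge A_k-o(k/N)$.

If $m<k$, then $\phi$ has the non-zero local index $\pm m-k$. It is therefore orthogonal to the states which are symmetric in the local frames. The analogue of $B$ in these frames is at least $1$ on such vectors, and at most $C\cK$ by \eqref{move}. So $\ev\cK\ge c$, and $E>A_k$, a contradiction.

If $m>k$, the same expansion and Lemma~\ref{sw}(d) give
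\[
E-A_k=\ev\cK+2\mu\ev\cP+o(\ev\cT)\ge(2-o(1))(m-k)>A_m-A_k,
\]
again a contradiction.
\end{proof}

\subsubsection{Positive density}

We first extract what we need from Theorem~\ref{HS}. For $1\le m\le N/2$ let $\mathcal V_m$ be the subspace of the motif with the single entry $m$. It contains the spins $K,K+1,\dots,N/2-1$ once each, where $K=N/2-m$.

\begin{lemma}\label{motif}
{\rm(a)} Let $l=\max(k,m)\ge1$. On the part of the sector $(k,m)$ orthogonal to $\mathcal V_m$, which is the whole sector if $k>m$, one has $A\ge A_l+2(l-1)/(N-1)$. In particular $A\ge B-1$ on the whole state space.

{\rm(b)} Let $m\ge\delta N$ for a fixed $\delta>0$, let $k<m$ with $B_m-B_k\le C$, and put $S=N/2-k$. The component of $\chi_m$ of spin $S-1$ lies in $\mathcal V_m$ and has squared norm at least $cS/N$. If $v_S,v_{S-1}\in\mathcal V_m$ are unit vectors of spins $S$ and $S-1$ with a common value $S^3\in\{0,\frac12\}$, then $|\ev{v_{S-1},\Lambda^3v_S}|\ge cN^2/\sqrt S$.
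\end{lemma}

\begin{proof}
(a) Consider a motif with $p\ge2$ entries which contributes to the sector. Clearly $m\le\sum_i|m_i|$. The spins listed in Theorem~\ref{HS} add up to $N/2-p$. If $s/2$ is any one of them, then $k\le N-p-s$. Choosing the one whose interval contains $N/2$ gives $k\le\sum_i|m_i|$.

The case $l=1$ is trivial. For $l\ge2$, decrease the $|m_i|$ to non-negative integers $l_i$ with sum $l$, at least two of them positive. Then
\[
\sum_im_i(N-m_i)\ge\sum_il_i(N-l_i)=l(N-l)+2\sum_{i<j}l_il_j\ge l(N-l)+2(l-1).
\]

(b) Let $z_x=e^{i\gamma x}$. Define a linear map $\iota$ on $\mathrm{Sym}^{N-m}\mathbb C^2\otimes\mathrm{Sym}^m\mathbb C^2$ by sending $u^{\otimes(N-m)}\otimes v^{\otimes m}$ to the part of $\bigotimes_x(u+z_xv)$ of degree $m$ in $v$. It commutes with $SU(2)$, its image has index $m$, and $u={\uparrow}$, $v={\downarrow}$ gives a multiple of $\chi_m$. We have
\[
\Lambda=\sum_{x\ne y}\frac{z_x+z_y}{z_x-z_y}\,\bS_x(P_{xy}-1),\qquad
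(P_{xy}-1)(u+z_xv)\otimes(u+z_yv)=(z_x-z_y)(u\otimes v-v\otimes u).
\]
The denominators cancel, and the four resulting sums are second derivatives of $\bigotimes_x(u+z_xv)$ in $u$ and $v$. Let $\mathbf L_1,\mathbf L_2$ be the spins of the two factors and $\mathbf D=\mathbf L_1-\mathbf L_2$. Collecting the four terms gives $\Lambda\iota=\iota\tilde\Lambda$ with
\[
\tilde\Lambda=m\mathbf L_1-(N-m)\mathbf L_2+2i\,\mathbf L_1\times\mathbf L_2=\tfrac N2\mathbf D+\tfrac12[\bS^2,\mathbf D]-K\bS .
\]
At $S^3=M$ the matrix element $D_S$ of $D^3$ between spins $S$ and $S-1$ is given by the standard formula
\[
D_S^2=\frac{(S^2-M^2)(S^2-K^2)((N/2+1)^2-S^2)}{S^2(4S^2-1)} .
\]
Thus $\tilde\Lambda^3$ lowers the spin with coefficient $(N/2-S)D_S$ and raises it with coefficient $(N/2+S)D_S$.

On spin $S$ the map $\iota$ multiplies squared norms by a number $\Gamma_S$. Since $\Lambda^3$ is Hermitian, $\Gamma_S(N/2+S)=\Gamma_{S-1}(N/2-S)$. So the image contains the spins $K,\dots,N/2-1$, and $\Lambda$ and $\bS$ generate it from the last of these. That one is the spin wave of index $m$, on which $A=A_m$. By Theorem~\ref{HS} and (a), the image is $\mathcal V_m$. The normalized matrix element of $\Lambda^3$ is $D_S(N^2/4-S^2)^{1/2}$. Since $S^2-K^2\ge S$ and $N/2-S\ge cN$, the second claim follows.

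Write $(2S+1)w_S$ for the weight of spin $S$ in $\chi_m$. The relevant squared Clebsch--Gordan coefficient is proportional to $(2S+1)/((N/2+S+1)!\,(N/2-S)!)$. Hence
\[
\frac{w_S}{w_{S-1}}=\frac{(N/2-S+1)(N/2-S)}{(N/2+S+1)(N/2+S)} .
\]
This ratio is always at most $e^{-4S/N}$, so normalization gives $w_K\ge c/N$. For $N/2-S\ge cN$ it is at least $e^{-CS/N}$. Since $S(S+1)-K(K+1)=N(B_m-B_k)\le CN$, the first claim follows.
\end{proof}

Let now $l=\max(k,m)$ and $l/N\to\beta>0$. If $k/N$ has a limit smaller than $\beta$, then $l=m$, and Proposition~\ref{compare}(i) gives $e(k,m)\ge A_m+cN$. If $k/N\to\beta$, we use Proposition~\ref{compare}(ii), $B_l-A_l\to\beta^2$ and
\[
2\beta^2+\tfrac23\pi^2\beta^2(1-\beta)^2\le\big(1+\tfrac8{81}\pi^2\big)\beta<1.98\,\beta .
\]
On the sector $(k,m)$ this gives, for large $N$,
\begin{equation}\label{sector}
H\ge A_l-1.99\,\beta+(B_l-B_k)+2(A-A_l).
\end{equation}
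In particular, by Lemma~\ref{motif}(a),
\begin{equation}\label{gap}
H\ge A_l+2\beta\quad\text{on the part of the sector orthogonal to }\mathcal V_m .
\end{equation}
This disposes of $k>m$. For $k<m$ we use the intertwining relation. Fix $\lambda=1.9$.

\begin{lemma}\label{ladder}
Let $m/N\to\beta>0$, $k<m$ and $e(k,m)\le A_m+\beta$. Then for large $N$
\[
e(k+1,m)\le e(k,m)-\lambda(B_{k+1}-B_k).
\]
\end{lemma}

\begin{proof}
Put $S=N/2-k$, so that $B_{k+1}-B_k=2S/N$. Let $\psi$ be a unit eigenvector in the sector with eigenvalue $E=e(k,m)$ and $S^3\in\{0,\frac12\}$. By \eqref{sector} and Lemma~\ref{motif}(a), $B_m-B_k\le3\beta$ and $|\ev{v_S,\psi}|^2\ge\frac14$. Let $\cD$ be the operator of Proposition~\ref{compare}(iii), centred at $B_m$. Then $\|\psi\|_\cD\le C$.

Let $\Pi$ project on spin $S-1$ and put $y=\Pi Y^3\psi/N^2$. This vector lies in the sector $(k+1,m)$. By Proposition~\ref{intertwine},
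\[
(H-E+\theta)y=\theta\,\Pi\Big(\frac{Y^3}{N^2}-\frac{J_0^3}{2\pi^2}\Big)\psi,\qquad\theta=\frac{8\pi^2S}{\eps N^3}\sim\frac{4S}N .
\]
Suppose that the lemma fails. Then $H-E+\theta\ge c\theta$ on the sector $(k+1,m)$. There we also have $\cD\le H-E+\theta+C$, and $\theta$ is bounded. With \eqref{flat} and Proposition~\ref{compare}(iii) this gives
\[
c\theta\|y\|_\cD^2\le\ev{y,(H-E+\theta)y}\le C\theta\|y\|_\cD/N .
\]
Hence $\|y\|\le C/N$.

On the other hand, $\|\chi_m\|_\cD\le C$ by \eqref{upper}, because $0\le B\le B_m$ on $\mathcal V_m$. As $\cD$ is positive and rotation invariant, Lemma~\ref{motif}(b) gives $\|v_{S-1}\|_\cD^2\le CN/S$. Since $\Lambda$ preserves $\mathcal V_m$, another use of \eqref{flat} yields
\[
|\ev{v_{S-1},y}|\ge\frac{|\ev{v_{S-1},\Lambda^3\psi}|}{\pi N^2}-\frac CN\sqrt{\frac NS}\ \ge\ \frac c{\sqrt S}.
\]
This contradicts $\|y\|\le C/N$.
\end{proof}

Iterating Lemma~\ref{ladder}, we find
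\begin{equation}\label{iterate}
e(k,m)\ge\min\{A_m+\beta,\ e(m,m)+\lambda(B_m-B_k)\}\qquad(k<m).
\end{equation}
Together with \eqref{upper}, \eqref{gap} and Lemma~\ref{dilute}, this shows that $e(k,m)>e(m,m)=e(m)$ for all $k\ne m$. That is the second inequality of Theorem~\ref{main}. The bounds \eqref{energy}, with $e(k,k)$ in the middle, follow from \eqref{upper}, \eqref{sector} and Lemma~\ref{dilute}.

The first inequality, $e(k,m)>e(k)$, also follows from these results, except when $k<m$ and $k/N$, $m/N$ have the same positive limit. By \eqref{iterate}, this last case is settled by the next lemma, which completes the proof of Theorem~\ref{main}.

\begin{lemma}\label{mono}
Let $\delta>0$, $\delta N\le m\le N/2$ and $K=N/2-m$. For large $N$ the function $f(m)=e(m)+\lambda B_m$ satisfies $f(m)>f(m-1)$. If $K\ge1$, then also $e(m)>e(m-1)$.
\end{lemma}

We prepare the proof by an observation. Call an operator \emph{negligible} if it is $O(\cD/N)$. \emph{Multiplication by a polynomial, on either side, preserves this property.} To see this, let $X$ be the real or imaginary part of some $\sigma_j^a$. Then $\|[X,[X,H]]\|\le C/N$, because $h_{x,x+1}$ commutes with $S_x^a+S_{x+1}^a$. Likewise $\|[X,[X,\cD]]\|\le C/N$. Therefore
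\[
e^{-itX}\cD e^{itX}+e^{itX}\cD e^{-itX}\le2\cD+Ct^2,
\]
and $\|e^{itX}\phi\|_\cD\le C(1+|t|)\|\phi\|_\cD$. Since $\|X\|\le1$, we can write $X=\int\varphi(t)e^{itX}dt$ with a Schwartz function $\varphi$. So $X$ is bounded for the norm $\|\cdot\|_\cD$, which proves the observation.

\begin{proof}[Proof of Lemma~\ref{mono}]
Let $\psi$ be a lowest unit eigenvector in the sector $(m,m)$. Then $\ev\cD\le C$. We use the sum rule
\begin{equation}\label{sumrule}
\ev{[X^\dagger,[\tilde H,X]]}=\ev{X^\dagger(\tilde H-\tilde E)X}+\ev{X(\tilde H-\tilde E)X^\dagger},
\end{equation}
valid when $\tilde H\psi=\tilde E\psi$, and always summed over the three components of $X$.

First take $\tilde H=H$ and $X=\sigma_1$, which shifts the index by one. The left side is $O(1/N)$, and $\ev{X^\dagger X}=\ev{XX^\dagger}\ge c$ by Proposition~\ref{compare}(iv). Hence $e(m+1)-2e(m)+e(m-1)\le C/N$. Summing over a window of length $\sqrt N$ and using $e(m)=A_m+O(1)$, we get
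\[
e(m)-e(m-1)\ge2K/N-C/\sqrt N .
\]
This proves the lemma unless $K\le C\sqrt N$.

In that remaining range the limiting circles are great circles. We take $\tilde H=H+\lambda B$ and
\begin{equation}\label{X}
X=\sigma_1-(\sigma_1\cdot\sigma_1)\,\sigma_{-1}.
\end{equation}
On a great circle $\sigma_1=X=\zeta:=(\mathbf e_1+i\mathbf e_2)/2$. So $\ev{X^\dagger X}$ and $\ev{XX^\dagger}$ tend to $\frac12$, and they differ by $O(1/N)$.

Next we evaluate the left side of \eqref{sumrule}. We have
\begin{equation}\label{motion}
[H,\sigma_j]=\frac{2i\omega_j}{N\eps}J_j,
\end{equation}
and $N[\sigma_l^a,[H,\sigma_j^b]]$ is a combination of basic observables with convergent coefficients. By the observation above and Proposition~\ref{compare}(iii), we may replace each basic observable $Z$ by $Z^\flat$. Commutators with the $\sigma_j$ generate rotations of the single spins, and so coincide with the classical Poisson brackets. By Proposition~\ref{compare}(iv), $N\ev{[X^\dagger,[H,X]]}$ therefore converges to the classical double bracket on a great circle. The same holds with $B$ in place of $H$.

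Great circles are critical points of both classical energies. Hence only their Hessians and the differential of $X$ enter. Let $u_l,v_l$ be the sums $N^{-1/2}\sum_xe^{i\gamma lx}S_x'^a$ for $a=1,2$, with limiting commutator $[u_l,v_{-l}]=i/2$. By \eqref{frame} and \eqref{Hr} with $\mu=0$, the quadratic parts and the differential are
\[
H^{(2)}=\sum_{l\in\mathbb Z}\big((l^2-1)|u_l|^2+l^2|v_l|^2\big),\qquad B^{(2)}=-u_0^2-|v_1|^2,\qquad
X^{(1)}=-\frac2{\sqrt N}(u_1\mathbf e_3+iv_0\zeta).
\]
The cubic term in \eqref{X} serves to cancel the contribution $2iN^{-1/2}v_2\bar\zeta$ of $\sigma_1$. As $|\zeta|^2=\frac12$, we obtain
\begin{equation}\label{dc}
N\ev{[X^\dagger,[H,X]]}\to4(\tfrac12-\tfrac14)=1,\qquad N\ev{[X^\dagger,[B,X]]}\to4(-\tfrac14-\tfrac14)=-2 .
\end{equation}

Extend $f$ by $f(N-m)=f(m)$ and put $t(m)=f(m)-f(m-1)$. The vectors $X\psi$ and $X^\dagger\psi$ have index $m\pm1$ and spins within distance one of $K$, so $B=B_m+o(1)$ on them. By \eqref{gap} and \eqref{iterate}, $\tilde H\ge f(m\pm1)$ on the sectors involved. Since $1-2\lambda=-2.8$, the relations \eqref{sumrule} and \eqref{dc} give
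\[
t(m)\ge(1+O(1/N))\,t(m+1)+(5.6-o(1))/N .
\]
At $m=\lfloor N/2\rfloor$ we have $t(m+1)=-t(m)$ for even $N$ and $t(m+1)=0$ for odd $N$. Downward induction yields $t(m)\ge2.7(2K+1)/N$ for $K\le C\sqrt N$. Finally $e(m)-e(m-1)=t(m)-3.8(K+1)/N$, which is positive for $K\ge1$.
\end{proof}

\subsection{Proof of Theorem \ref{foel}}

By Theorem~\ref{main}, $E_N(N/2-m)=\eps\,e(m)$. For $1\le m\le N/4$ the bounds \eqref{energy} imply $e(m)>e(m-1)$. For the other $m\le N/2-1$ this is Lemma~\ref{mono}. This proves the first assertion.

Let $N$ be even, let $\psi$ be a lowest singlet, and put $E=e(N/2)$ and $\Delta=e(N/2-1)-E$. With $X$ as in \eqref{X}, we claim that
\begin{equation}\label{slow}
|\ev{\phi,[H,X^a]\psi}|\le C\|\phi\|_\cD/N\qquad\text{for all }\phi .
\end{equation}
We compute modulo negligible operators, so that polynomials commute. Since $\sigma_0\psi=0$, we may also discard polynomial multiples of $\sigma_0$. Let $\mathfrak m$ be the ideal generated by the components of the $\sigma_j$ with $|j|\ge2$. By Proposition~\ref{compare}(iii), $\mathfrak m^2\equiv0$.

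Next, $N^{-1}\sum_xe^{i\gamma lx}\bS_x\cdot\bS_{x+1}\equiv\frac14\delta_{l0}$, because $H\le\cD+CN$. Taking $l=0,1,\pm2$ gives
\[
2\sigma_1\cdot\sigma_{-1}\equiv1,\qquad\sigma_{-1}\cdot\sigma_2\equiv0,\qquad\sigma_{\pm1}\cdot\sigma_{\pm1}\in\mathfrak m .
\]
By \eqref{motion}, $[H,\sigma_1]\equiv3i\,\sigma_{-1}\times\sigma_2$ and $[H,\sigma_{-1}]\in\mathfrak m$. Therefore
\[
[H,X]\equiv3i\big(\sigma_{-1}\times\sigma_2-2(\sigma_1\cdot(\sigma_{-1}\times\sigma_2))\,\sigma_{-1}\big).
\]
Apply the identity
\[
(a\cdot(b\times c))\,b=(a\cdot b)\,b\times c+(b\cdot b)\,c\times a+(b\cdot c)\,a\times b
\]
with $(a,b,c)=(\sigma_1,\sigma_{-1},\sigma_2)$. It shows that $[H,X]\equiv0$, which proves \eqref{slow}. The same argument applies to $X^\dagger$.

The vector $X^a\psi$ lies in a sector of spin $1$ and index $N/2\pm1$. Write it as $y+r$, where $y$ belongs to the lowest multiplet of that sector and $r$ is orthogonal to it. Since $\mathcal V_{N/2-1}$ contains only one triplet, \eqref{gap} and the min-max principle give $H-E\ge c$ on the complement of the lowest multiplet. So
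\[
c\|r\|_\cD^2\le\ev{r,(H-E)r}=\ev{r,[H,X^a]\psi}\le C\|r\|_\cD/N .
\]
Hence $\|r\|_\cD=O(1/N)$, and $\ev{X^\dagger(H-E)X}=\Delta(\frac12+o(1))+O(N^{-2})$. The same holds with $X$ and $X^\dagger$ exchanged. Now \eqref{sumrule} and \eqref{dc} give $\Delta=(1+o(1))/N$. Multiplying by $\eps\sim2\pi^2/N^2$ completes the proof. \qed

\section*{Appendix}

\subsection*{Proof of Proposition \ref{intertwine}}

Put $j_x=\bS_x\times\bS_{x+1}$ and $h=h_{x,x+1}$. Then $[h,\bS_{x+1}]=-[h,\bS_x]=ij_x$, and $[h,j_x]$ is a multiple of $\bS_x-\bS_{x+1}$. The kernel $1-2r/N$ of $Y$ is odd on $\mathbb Z_N\setminus\{0\}$ and decreases by $2/N$ at each step. Therefore
\[
[h,Y]=\frac{4i}N\sum_{y\ne x,x+1}j_x\times\bS_y+2\Big(1-\frac2N\Big)[h,j_x].
\]
On the other hand, $[\bS^2,j_x]=2i\sum_{y\ne x,x+1}j_x\times\bS_y-2[h,j_x]$. On summing over $x$ the terms $[h,j_x]$ telescope, and the claim follows. \qed

\subsection*{Proof of Proposition \ref{compare}}

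\emph{Step 1: the classical limit.} Consider unit vectors with $\ev H\le CN$. The $\sigma_j$ are bounded and commute asymptotically. Along a subsequence their moments converge to those of the Fourier coefficients $s_j$ of a random function $s:\mathbb R/\mathbb Z\to\mathbb R^3$. We have $|s|\le1$, because every component of a local average of $2\bS_x$ has norm at most one.

Testing against trigonometric polynomials shows that the functions $t\mapsto\ev{H_{\lfloor tN\rfloor}}/N$ converge weakly to $\frac14(1-\mathbb E\int s(u)\cdot s(u+t)\,du)$. By \eqref{move} this limit is at most $2\pi^2t^2\liminf\ev H/N$. Letting $t\to0$ gives $|s|=1$ and the first of the relations
\begin{equation}\label{classical}
\liminf\frac{\ev H}N\ge\frac14\mathbb E\sum_jj^2|s_j|^2,\qquad
\frac{\ev A}N\to\frac14\mathbb E\sum_j|j||s_j|^2,\qquad
\frac{\ev B}N\to\frac14\mathbb E\sum_{j\ne0}|s_j|^2 .
\end{equation}
The other two follow from the weak convergence, since the distances $|r|\le\eta N$ contribute only $O(\eta)$ by \eqref{move}.

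The expectation of a basic observable also converges to its classical value. Indeed, up to an error $O(\eta)$ it can be replaced by a two-spin observable with a bounded, piecewise continuous kernel, and such a kernel is approximated in $L^1$ by trigonometric polynomials. The replacements are as follows.
\begin{itemize}
\item In $Y$ and $\Lambda$ we drop the distances $|r|\le\eta N$, using $\sum_x|\ev{\bS_x\times\bS_{x+r}}|\le C|r|$. This bound follows from \eqref{odd} and \eqref{move}.
\item In $S_x^aS_{x+1}^b$ we replace $x+1$ by $x+r$ and average over $\eta N\le r\le2\eta N$, using the same two facts.
\item In $J_l$ we replace $j_x$ by $\bS_x\times\bS_{x+r}/r$ and average in the same way. Dyadic subdivision and \eqref{area} show that $\bS_x\times\bS_{x+r}-\sum_{s<r}j_{x+s}=O(r\sum_{s<r}h_{x+s,x+s+1})$, which controls the error.
\end{itemize}
Consequently
\begin{equation}\label{Zclassical}
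\lim|\ev{Z^\sharp}|\le C\,\mathbb E\sum_{|j|\ge2}|j||s_j|^2 .
\end{equation}

By \eqref{odd} and \eqref{move}, both $A$ and $NZ^\sharp$ are $O(\eta H+C_\eta N)$ for every $\eta>0$. So the ground state of $H-2A+B$ has $\ev H\le CN$, and \eqref{classical} proves (i). A curve on the unit sphere with only the modes $0,\pm1$ satisfies $s_1\cdot s_1=s_0\cdot s_1=0$, and is therefore a circle. Hence \eqref{classical} also proves (iv).

\emph{Step 2: choice of a circle.} For a small complex constant $z$ consider
\[
\mathcal H=H-2A+B+(B-B_k)^2/N-N\Re(zZ^\sharp).
\]
We show that its lowest eigenvalue $E$ is bounded below by a constant, and by $-\beta^2-\frac23\pi^2\beta^2(1-\beta)^2-o(1)$ if $z=0$. This gives (ii). Since $A\ge B-1$, it also gives (iii).

The product state along a circle with $\nu^2=4k(N-k)/N^2$ shows that $E\le C$. Let $\psi$ be a ground state. By \eqref{classical} and \eqref{Zclassical}, its classical limit is a random circle. Fix a small $\tau>0$ and choose the circle which maximizes $\ev{\psi,e^{-\tau\cN}\psi}$. The operator $\cN/N$ of any circle is an affine function of $\sigma_0,\sigma_{\pm1}$, so the maximum is at least $e^{-o(N)}$.

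From now on we use the frames of this circle and the vector $\phi$ of \eqref{weight}. For every $\eta>0$ the event $\cN>\eta N$ has exponentially small probability in $\phi$. Hence $\ev\cN=o(N)$ and $\ev\cR=o(\ev\cT)$. The formulas below are symmetric under $(\mu,l)\mapsto(-\mu,-l)$, so we may assume $\mu\ge0$.

Let $X$ be $N^{-1/2}$ times a component of $\bS$, or $N^{-1/2}\sum_xS_x'^2$. The group $e^{itX}$ rotates the circle or changes its opening angle. Maximality thus gives $\ev{\psi,[X,[X,W^2]]\psi}\ge0$. With $X_\pm=W^{\mp1}XW^{\pm1}$ this reads
\[
\|(X_+-X_-)\phi\|^2\le-\ev{[X_+,X_-]}\le C\tau .
\]
Since $X_+-X_-=2\sinh(\tau/2)[\cN,X]$, formula \eqref{frame} yields
\begin{equation}\label{gauge}
\nu^2\|(\hb_0-\hb_0^\dagger)\phi\|^2+\|(\hb_0+\hb_0^\dagger)\phi\|^2+\|(\mu_+\hb_{-1}^\dagger+\mu_-\hb_1)\phi\|^2\le C/\tau .
\end{equation}

\emph{Step 3: the quadratic Hamiltonian.} Insert \eqref{frame} into \eqref{Hr}. The constant and linear terms of $H_r/\eps_r$ do not depend on $r$, so they cancel in $H-2A+B$. By Lemma~\ref{sw}(a,b), the remaining terms of $H_r/\eps_r$ are $O(\cT)$, uniformly in $r$.

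In $A$ and $B$ the distances $|r|\le\eta N$ have total weight $O(\eta)$. For larger distances, the cubic and quartic terms are $O_\eta(\sqrt{\cR\cT})$, and the quadratic terms conserving $\cN$ are sums of the $\hn_l$ with coefficients $O_\eta(1)$. We truncate these sums at $|l|=L$ by Lemma~\ref{sw}(c), and the pair terms by Lemma~\ref{sw}(b). To $H$ we apply Lemma~\ref{sw} directly. For $L$ large in terms of $\eta$ the result is
\[
H-2A+B=Q+\cK_L+O(\eta\cT)+O_{\eta,L}(\sqrt{\cR\cT}).
\]
Here $Q$ is the truncated, normally ordered Hessian of the classical energy $\frac N4\sum_{j\ne0}(|j|-1)^2|s_j|^2$. By \eqref{frame} it equals $\sum_{l=1}^LQ_l$, where
\begin{align*}
Q_1&=\mu_+^2\hn_1+\mu_-^2\hn_{-1}-2\mu_+\mu_-\Re\hb_1\hb_{-1},\\
Q_l&=(l-1+\mu)^2\hn_l+(l-1-\mu)^2\hn_{-l}+2\mu_+\mu_-\big(\hn_l+\hn_{-l}-2(1-l/L)\Re\hb_l\hb_{-l}\big)\qquad(l\ge2).
\end{align*}
The omission of the factor $1-1/L$ in $Q_1$ is covered by the error term.

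We have $\ev{Q_1}\ge\|(\mu_+\hb_1-\mu_-\hb_{-1}^\dagger)\phi\|^2-\mu_-^2$. For $l\ge2$ we use
\[
2|\ev{\hb_l\hb_{-l}}|\le a^{-1}\ev{\hn_l}+a\ev{\hn_{-l}+1},\qquad a>0 .
\]
Put $q=\ev{Q+\cK_L}$. The choice $a=2\mu_+\mu_-/(l-1)^2$ gives
\begin{equation}\label{qlow}
q\ge-\mu_-^2-\tfrac23\pi^2\mu_+^2\mu_-^2,
\end{equation}
and twice this value of $a$ gives
\begin{equation}\label{coercive}
q+C\ge\|(\mu_+\hb_1-\mu_-\hb_{-1}^\dagger)\phi\|^2+\ev{\cK_L}+\sum_{l=2}^L\Big(\tfrac12(l-1)^2\ev{\hn_l}+(l-1-\mu)^2\ev{\hn_{-l}}\Big).
\end{equation}

\emph{Step 4: the remaining terms.} Expand $NZ^\sharp$ in $b_x$, $b_x^\dagger$ and $n_x$. Up to an operator of bounded norm, its constant and linear terms are the value and the gradient of the corresponding classical expression on the circle. Both vanish, since that expression is quadratic in the modes $|j|\ge2$.

The other terms are $O(\cT)$ by Lemma~\ref{sw}(a,b). For $J_l$, $Y$ and $\Lambda$ one uses here that $\bS_x\times\bS_{x+r}$ is a rotation of $\bS'_x\times\bS'_{x+r}$, plus two-site terms whose coefficients are trigonometric polynomials in $\gamma x$ of size $O(\gamma|r|)$. The sum over $x$ of the nonlinear terms is therefore $O(\gamma|r|\cT)$. Thus $NZ^\sharp=O(\cT)$.

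Let $B'$ and $B''$ be the Hermitian and anti-Hermitian parts of $W(B-B_k)W^{-1}$. The term $(B-B_k)^2/N$ contributes $(\|B'\phi\|^2-\|B''\phi\|^2)/N$ to \eqref{weight}. Writing $B$ in terms of $\bS^2$ and using \eqref{frame}, we find
\[
\|B''\phi\|^2\le C\tau^2N\ev{\cN+1},\qquad\ev{B'}=N\nu^2/4-B_k+o(N).
\]
Altogether, for large $N$,
\begin{equation}\label{final}
E\ge q+\|B'\phi\|^2/N-C(\eta+\tau^2+|z|)\ev\cT,
\end{equation}
where $C$ does not depend on $\eta$, $\tau$ or $z$.

By \eqref{coercive} and Lemma~\ref{sw}(c), $\ev\cT\le Cq+C\ev{\cN+1}$. Since $E\le C$ and $\ev\cN=o(N)$, it follows from \eqref{final} that $\|B'\phi\|=o(N)$. Hence $\mu_-\to\beta$. In particular $\nu$ and $1-\mu$ stay bounded away from zero. Now \eqref{gauge} and \eqref{coercive} together control all modes, and
\[
\ev\cT\le C(q+C/\tau).
\]
Inserting this and \eqref{qlow} in \eqref{final} shows that $E\ge-C$ when $\eta$, $\tau$ and $|z|$ are small constants. For $z=0$ it gives
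\[
\liminf E\ge-\beta^2-\tfrac23\pi^2\beta^2(1-\beta)^2-C(\eta/\tau+\tau).
\]
Letting first $\eta\to0$ and then $\tau\to0$ finishes the proof. \qed

\end{document}
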